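\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\FOt}{\ensuremath{\mathrm{FO}^2}}
\newcommand{\Ct}{\ensuremath{\mathrm{C}^2}}
\newcommand{\Call}{\ensuremath{\mathrm{C}^2[{\downarrow},{\downarrow^+},{\rightarrow},{\rightarrow^+},{\prec},\tau_{com}]}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Post}{\operatorname{Post}}
\newcommand{\Int}{\operatorname{int}}

\title{Deciding Two-Variable Logic with Counting\\ and Binary Relations on Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over finite trees, two-variable logic is known to stay decidable when it is given either counting quantifiers or uninterpreted binary relations. We prove that it stays decidable when it is given both, even if the document order is available as well.

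The proof rests on the existence of semilinear inductive invariants for a class of counter systems on unranked trees. This class includes the extended branching vector addition systems of Jacquemard, Segoufin and Dimino. It follows that two-variable logic on data trees, with the descendant and following-sibling relations, is decidable too.
\end{abstract}

\section{Introduction}

\paragraph*{Two-variable logics on trees}
Consider finite ordered trees with the child relation $\downarrow$, the next-sibling relation $\rightarrow$, and their transitive closures. Satisfiability of the two-variable logic \FOt{} over such trees is \textsc{ExpSpace}-complete~\cite{Benaim}. Bednarczyk, Charatonik and Kiero\'nski~\cite{BCK} obtained the same complexity for \FOt{} with uninterpreted binary relations, and for the logic with counting quantifiers, \Ct, without such relations. For the combination of the two they gave only a lower bound: it is at least as hard as non-emptiness of vector addition tree automata, that is, as reachability in branching vector addition systems with states (BVASS). The combination is known to be decidable over words~\cite{CW}, and over forests accessed through the child relation alone~\cite{CGPW}.

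A related question concerns \emph{data trees}, which carry an additional equivalence relation. Boja\'nczyk, Muscholl, Schwentick and Segoufin~\cite{BMSS} decided \FOt{} on data trees without the transitive relations, showed that the full logic is BVASS-hard, and left its decidability open. Jacquemard, Segoufin and Dimino~\cite{JSD} proved the full logic equivalent to reachability in \emph{extended} BVASS, in which arbitrarily many tokens from one subtree can be merged with equally many from another.

\paragraph*{Counter systems}
Bizi\`ere, Leroux and Sutre~\cite{BLS} have recently decided BVASS reachability. Extending Leroux's method for vector addition systems~\cite{Leroux}, they show that non-reachability is always witnessed by a semilinear inductive invariant. Guttenberg, Keskin and Meyer~\cite{GKM} have decided reachability for pushdown vector addition systems. These results do not apply directly to the two logics above. For \Ct{} one needs three kinds of counters at once. Edges between ancestors and descendants give BVASS counters. Edges between different subtrees give counters that cancel against each other. Edges between siblings give counters that must be zero at the end of every list of children.

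\paragraph*{Our contribution}
We decide the combined logic. We also allow the document order $\prec$, and a side condition in monadic second-order logic (MSO).

\begin{theorem}\label{t:main}
Satisfiability of \Call{} over finite trees is decidable. It remains decidable if the model must also satisfy a given MSO sentence over the unary and navigational symbols.
\end{theorem}

Most of the work goes into Theorem~\ref{t:inv}, which provides semilinear invariants for a class of systems covering all three kinds of counters. The same theorem settles the question about data trees (Theorem~\ref{t:data}). Its proof uses no earlier decidability result for reachability, and it gives new proofs for branching and pushdown systems. We obtain no upper bound on complexity. The lower bounds above and~\cite{CO,Leroux21} exclude a primitive recursive one.

Several ingredients come from earlier work. The search for a semilinear invariant is the method of~\cite{Leroux}. Our filled linear sets are the asymptotic overapproximations of Guttenberg, Czerwi\'nski and Lasota~\cite{GCL}, and Lemma~\ref{l:tame} follows their treatment of non-degenerate intersections. The sets $W_n$ below play the role of the attractors of~\cite{BLS}, and Lemma~\ref{l:strips} is a simple relative of the face stripping used there. Pumping in both directions and induction on the dimension of a vector space are familiar from the classical reachability algorithm, see~\cite{LS}. Well-quasi-orders on branching runs appear in~\cite{LPSS,BLS}. The colouring in Section~\ref{s:logic} adapts the star types and chromatic structures of Pratt-Hartmann~\cite{PH}.

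\section{Preliminaries}

\subsection{Logics, trees and atomic types}

We follow the notation of~\cite{BCK}. A signature consists of unary symbols, a set $\tau_{com}$ of uninterpreted binary symbols, and the \emph{navigational} symbols ${\downarrow},{\downarrow^+},{\rightarrow},{\rightarrow^+},{\prec}$. Trees are finite, ordered and unranked, and $x\prec y$ means that $x$ comes before $y$ in the preorder traversal. The logic \Ct{} has the variables $x,y$, equality, and the quantifiers $\exists^{\le C}$, $\exists^{\ge C}$.

If $x\prec y$, then exactly one of the following holds:
\begin{itemize}\itemsep0pt
\item $y$ is a child of $x$;
\item $y$ is a \emph{far descendant} of $x$, that is, a descendant but not a child;
\item $y$ is the next sibling of $x$;
\item $y$ is a \emph{far sibling} of $x$, that is, a following sibling but not the next one;
\item the pair is \emph{free}, that is, none of the above holds.
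\end{itemize}
These five cases and their converses are the ten \emph{positions}. A \emph{$1$-type} is a complete atomic description of a node. A \emph{$2$-type} $\beta$ is such a description of an ordered pair of distinct nodes, including their $1$-types and their position. We write $\beta^{-1}$ for the type of the reversed pair.

\subsection{Normal form}

A sentence is in \emph{normal form} if it has the shape
\[
\varphi=\bigwedge_i\forall x\,\bigl(\lambda_i(x)\Rightarrow\exists^{\bowtie_i C_i}y\,(x\ne y\wedge\chi_i(x,y))\bigr),
\]
with $\lambda_i,\chi_i$ quantifier-free and ${\bowtie_i}\in\{\le,\ge\}$. From any sentence one can compute a normal form sentence, with additional unary symbols, such that the models of the former are exactly the reducts of the models of the latter.

This is the usual renaming. An innermost subformula $\exists^{\ge C}y\,\chi$ is replaced by a fresh atom $P(x)$, and we require at least $C$ witnesses where $P$ holds and at most $C-1$ elsewhere. The witness $y=x$ is removed by distinguishing whether $\chi(x,x)$ holds and adjusting the bound. An impossible requirement is written as $\exists^{\ge1}y\,(x\ne y\wedge\bot)$, which also lets us assert the quantifier-free formula left at the end.

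\subsection{Tame sets}

A \emph{linear set} is a set $L=\{b+\sum_j n_jf_j: n_j\in\N\}\subseteq\Z^d$. It always comes with a fixed \emph{base} $b$ and a finite list of \emph{periods} $f_j$. Its dimension is that of the span of its periods. An \emph{inner vector} of $L$ is a sum $\sum_j n_jf_j$ with all $n_j\ge1$. \emph{Semilinear} sets, the finite unions of linear sets, are effectively the sets definable in Presburger arithmetic~\cite{GS}. By Dickson's lemma, upward closed and downward closed subsets of $\N^d$ are semilinear.

\begin{definition}
A set $X\subseteq\Z^d$ \emph{fills} a linear set $L$ if for every $x\in L$ and every inner vector $w$ of $L$ we have $x+nw\in X$ for all large $n$. The set $X$ is \emph{tame} if for every semilinear $\Phi$ the set $X\cap\Phi$ is covered by finitely many linear subsets of $\Phi$, each filled by $X$.
\end{definition}

For example, $\{(x,y)\in\N^2:y\le2^x\}$ fills $\N^2$. Semilinear sets are tame, and so are finite unions of tame sets. The image of a tame set under an integer affine map $\pi$ is tame: take a cover inside $\pi^{-1}(\Phi)$ and apply $\pi$ to it.

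\begin{lemma}\label{l:tame}
Let $X_1,\dots,X_k$ be tame, let $\pi_1,\dots,\pi_k$ be integer linear maps, and let $\Phi$ be semilinear. Then $Y=\{x\in\Phi:\pi_i(x)\in X_i\text{ for all }i\}$ is tame. If $Y$ is empty, then it stays empty when each $X_i$ is enlarged to a suitable semilinear set.
\end{lemma}

\begin{proof}
Since $\Phi$ is arbitrary, for the first claim it suffices to cover $Y$ by linear subsets of $\Phi$ that it fills. For both claims we may assume that $\Phi$ is linear, and we use induction on its dimension $e$.

Cover $X_i\cap\pi_i(\Phi)$ by linear sets $L_{ij}\subseteq\pi_i(\Phi)$ filled by $X_i$. Let $U_i\supseteq X_i$ be the union of these sets and of the complement of $\pi_i(\Phi)$. The set $\{x\in\Phi:\pi_i(x)\in U_i\text{ for all }i\}$ contains $Y$. It is a finite union of linear sets $L$, each mapped by every $\pi_i$ into a single $L_{ij}$.

Suppose that such an $L$ has dimension $e$, and let $w$ be an inner vector of it. The cone generated by the periods of $\pi_i(L)$ is contained in that of $L_{ij}$, and the two have the same span. So $\pi_i(w)$ is relatively interior to the latter cone, and $l\pi_i(w)$ is an inner vector of $L_{ij}$ for some $l\ge1$. For $x\in L$, apply the definition of filling to the points $\pi_i(x+rw)$, $0\le r<l$. This gives $\pi_i(x+nw)\in X_i$ for all large $n$. Hence $Y$ fills $L$.

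The sets $L$ of smaller dimension are handled by induction. If $Y$ is empty, only these occur, and we intersect $U_i$ with the supersets of $X_i$ obtained for them.
\end{proof}

In particular, the image of a tame set under a semilinear relation is tame.

\section{Counter systems on unranked trees}\label{s:sys}

Fix a finite set $Q\subseteq\N$ of states and a dimension $d$. A \emph{configuration} is a pair $c=(q,x)\in Q\times\N^d$. Sums, differences, inequalities and linear forms refer to the vector $x$, and for a vector $e$ we let $c+e=(q,x+e)$. An \emph{inference} $c_1\dots c_m\vdash c$ consists of $m\ge0$ configurations, its \emph{premises}, and a configuration $c$, its \emph{conclusion}. Given a set of inferences and a set $Y\subseteq(Q\times\N^d)\times\N^r$ of configurations with \emph{weights}, put
\[
\Post(Y)=\{(c,w_1+\dots+w_m): c_1\dots c_m\vdash c\text{ and }(c_i,w_i)\in Y\text{ for all }i\}.
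\]

\begin{definition}\label{d:sys}
A \emph{counter system} is a set of inferences with the following properties.
\begin{itemize}
\item[(M)] Adding the same vector from $\N^d$ to one premise and to the conclusion of an inference gives an inference.
\item[(C)] There is a number $k$ such that, for every inference $(q_1,x_1)\dots(q_m,x_m)\vdash c$, every nonempty $P\subseteq\{1,\dots,m\}$ contains a set of at most $k$ \emph{carriers} with this property. Let $J$ be a set of coordinates. Replace each $x_i$, $i\in P$, by some $x_i'\in\N^d$ equal to $x_i$ outside $J$, so that $x_i'\ge\sum_{j\in P}x_j$ holds on $J$ for every carrier $i$. Then the new premises have $c+\sum_{i\in P}(x_i'-x_i)$ as a conclusion.
\item[(T)] For every $r\ge0$ and every tame set $Y$ of weighted configurations, $\Post(Y)$ is tame. Moreover, each semilinear superset of $\Post(Y)$ contains $\Post(Y')$ for some semilinear $Y'\supseteq Y$.
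\end{itemize}
\end{definition}

Condition (C) says that the tokens needed from many premises can be supplied by a few of them. A set of configurations is \emph{inductive} if it contains the conclusion of every inference whose premises it contains. The \emph{reachable} configurations form the least inductive set.

\begin{theorem}[Invariant theorem]\label{t:inv}
The set of reachable configurations of a counter system is tame. Each of its semilinear supersets contains a semilinear inductive set.
\end{theorem}

The proof takes Sections~\ref{s:layers}--\ref{s:end} and goes by induction on dimension. Regions where a counter or some other linear quantity is bounded have smaller dimension, and we handle them one layer at a time. The rest is a semilinear set $W_n$ which derivations never leave. It may contain unreachable configurations, but we show that for large $n$ it lies inside any given semilinear superset of the reachable ones. None of the constructions needs to be effective.

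\subsection{Restrictions and layers}\label{s:layers}

Fix a counter system. For a rational subspace $V\subseteq\mathbb R^d$, a \emph{$V$-cell} is a nonempty set of the form $\{q\}\times(\N^d\cap(b+V))$. A \emph{restriction} $(V,\mathcal K,X,\Lambda)$ consists of such a subspace, a finite set $\mathcal K$ of $V$-cells with union $\Omega$, a tame set $X$ of configurations, and a tame set $\Lambda\subseteq\Omega$. Every linear subset of $\Omega$ lies in one cell, and its periods are nonnegative vectors of $V$.

A \emph{run} is a finite tree labelled by members of $\Omega$. Its leaves are in $\Lambda$. Each inner node is the conclusion of an inference whose premises are its children and possibly some further members of $X$. Let $R$ be the set of roots of runs.

For $c,c'\in\Omega$ and $Y\subseteq\Omega$, write $c\to_Yc'$ if some inference with conclusion $c'$ has $c$ as one premise, called \emph{main}, and all its other premises in $X\cup Y$. Give weight $(1,c)$ to each $c\in Y_0$ and weight $0$ to each member of $X\cup Y$, and consider the total weights with first entry $1$. Then (T) yields:
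\begin{itemize}
\item[(T$'$)] For tame $Y_0,Y\subseteq\Omega$, the relation $\{(c,c'):c\in Y_0,\ c\to_Yc'\}$ is tame. If it is contained in a semilinear relation, it stays so when $Y_0$ and $Y$ are enlarged to suitable semilinear sets.
\end{itemize}

A semilinear set $Z\subseteq\Omega$ is \emph{initial} if $c\in R$ and $c\to_Rc'\in Z$ imply $c\in Z$. Finite unions of initial sets are initial. A \emph{$Z$-invariant} is a semilinear $I$ with $R\cap Z\subseteq I\subseteq Z$ such that $c\in I$ and $c\to_Ic'\in Z$ imply $c'\in I$. An initial set $Z$ is \emph{good} if $R\cap Z$ is tame and each of its semilinear supersets contains a $Z$-invariant. The empty set is good.

We prove that \emph{$\Omega$ is good in every restriction}. Theorem~\ref{t:inv} is the case $V=\mathbb R^d$, $\Omega=Q\times\N^d$, $X=\emptyset$, $\Lambda=\Post(\emptyset)$.

Suppose otherwise. Choose a counterexample, and a cover of $\Lambda$ by linear sets $L_1,\dots,L_s\subseteq\Omega$ filled by $\Lambda$, so that $(\dim V,|\mathcal K|,s)$ is lexicographically least. These objects stay fixed until the end of Section~\ref{s:end}. A finite $\Omega$ is good, so $\mathcal K\ne\emptyset$ and $V\ne\{0\}$.

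Call $Y\subseteq\Omega$ \emph{thin} if $R\cap Y$ misses some cell of $\mathcal K$, or if some integer linear form that is not identically zero on $V$ is bounded on $R\cap Y$.

\begin{lemma}[Layer lemma]\label{l:layer}
If $Z'\subseteq Z$ are initial, $Z'$ is good and $Y=Z\setminus Z'$ is thin, then $Z$ is good.
\end{lemma}

\begin{proof}
The set $R\cap Y$ lies in a set $\Omega_1\subseteq\Omega$ which is either a union of fewer cells of $\mathcal K$, or a finite union of cells of a proper subspace of $V$. Let $R'=R\cap Z'$. Consider the restriction on $\Omega_1$ with the tame sets
\[
X_1=X\cup R',\qquad \Lambda_1=\Omega_1\cap\bigl(\Lambda\cup\{c':c\to_{R'}c'\text{ for some }c\in R'\}\bigr).
\]
By minimality, $\Omega_1$ is good in this restriction. Its set $R_1$ of roots is contained in $R$. Since $Z$ is initial, induction on runs gives $R\cap Y\subseteq R_1$. So $R\cap Z=R'\cup(R_1\cap Y)$ is tame.

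Let $\Phi\supseteq R\cap Z$ be semilinear. By (T$'$) there is a semilinear $U$ with $R\cap Z\subseteq U\subseteq\Phi\cap Z$ such that, whenever $c\in U$ and $c\to_Uc'$,
\begin{equation}\label{e:U}
c'\in Z'\Rightarrow c\in Z',\qquad c'\in Y\Rightarrow c'\in\Omega_1 .
\end{equation}
In the new restriction choose an $\Omega_1$-invariant $I_1\subseteq U\cup(\Omega\setminus Y)$. Put $H=I_1\cap Y$, so that $R\cap Y\subseteq H\subseteq U$. The tame set $E=H\cup R'$ has the property
\begin{equation}\label{e:E}
c\in E\text{ and }c\to_Ec'\in Y\quad\text{imply}\quad c'\in H.
\end{equation}
Indeed, $c'\in\Omega_1$ by~\eqref{e:U}. If some premise is in $H$, then $c'\in I_1$ by invariance. Otherwise $c'\in\Lambda_1\subseteq I_1$.

By (T$'$), property~\eqref{e:E} also holds for some semilinear $E'\supseteq E$ in place of $E$. Choose a $Z'$-invariant $I'\subseteq U\cap E'$ and put $I=H\cup I'\subseteq\Phi$. Let $c\in I$ and $c\to_Ic'\in Z$. If $c'\in Y$, then $c'\in H$. If $c'\in Z'$, apply~\eqref{e:U} with each premise from $I$ in turn as the main one. All these premises are then in $Z'$, hence in $I'$, and so $c'\in I'$. Thus $I$ is a $Z$-invariant.
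\end{proof}

\subsection{Large runs}

A \emph{step} is a pair $c\to_Rc'$, and its \emph{effect} is the vector $c'-c$. A \emph{path} is a sequence of steps, each ending in the cell where the next one starts. Its effect is the sum of their effects. A \emph{cycle} is a path from a cell to itself, possibly empty.

By Lemma~\ref{l:layer}, $\Omega$ is not thin, so $R$ meets every cell. There is also a path from any cell to any other. Otherwise the union $Z$ of some nonempty proper subset of $\mathcal K$ would be initial, and both $Z$ and $\Omega\setminus Z$ would be thin. We fix a cell $\kappa_0$.

Let $A$ be the set of \emph{active} coordinates, those not identically zero on $V$. The other coordinates are constant on each cell. We write $\bar c\in\N^A$ for the active part of $c$. A vector of $V$ is \emph{positive} if all its active coordinates are positive.

A path $(c_1\to_Rc_1'),(c_2\to_Rc_2'),\dots$ is \emph{enabled} at $x\in\N^A$ if, for each $i$, adding to $x$ the effects of the first $i-1$ steps gives at least $\bar c_i$ on $A$. It is enabled at a configuration $c$ of its first cell if it is enabled at $\bar c$. If moreover $c\in R$, then by (M) we can \emph{execute} the path, extending a run for $c$ to a run for $c$ plus the effect. Every path is enabled once all active coordinates are large enough.

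\begin{lemma}\label{l:strips}
For each cell $\kappa$ let $D^\kappa\subsetneq\N^A$ be downward closed. For $J\subseteq A$ put
\[
D_J=\bigcup_{\kappa\in\mathcal K}\{c\in\kappa:\bar c+\N^J\subseteq D^\kappa\},
\]
where $\N^J$ consists of the vectors supported on $J$. Then $D_J$ is semilinear and $D_J\setminus\bigcup_{J'\supsetneq J}D_{J'}$ is thin.
\end{lemma}

\begin{proof}
The set $D_J$ is downward closed in each cell, and $D_A=\emptyset$. Let $K$ bound the entries of the minimal vectors of the sets $\N^A\setminus D^\kappa$, and let $i\in A\setminus J$. If $c\in D_J$ and $\bar c(i)\ge K$, then $c\in D_{J\cup\{i\}}$. So coordinate $i$ is bounded on the difference.
\end{proof}

\begin{lemma}\label{l:large}
For every $K$ there is a run whose root lies in $\kappa_0$ and has all active coordinates at least $K$, and which has $s$ distinct leaves lying in $L_1,\dots,L_s$ respectively.
\end{lemma}

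\begin{proof}
Let $D^\kappa$ be the downward closure of $\{\bar c:c\in R\cap\kappa\}$. Suppose that $D^{\kappa_0}\ne\N^A$. As every cell has a path to $\kappa_0$, we have $D^\kappa\ne\N^A$ for all $\kappa$. By (M), steps do not leave any of the sets $D_J$ of Lemma~\ref{l:strips}. List the subsets of $A$ as $J_1,J_2,\dots$ by nondecreasing size. Then the sets $Z_j=\Omega\setminus\bigcup_{i>j}D_{J_i}$ are initial, $Z_0$ misses $R$, and each $Z_j\setminus Z_{j-1}$ is thin. By Lemma~\ref{l:layer}, $\Omega$ is good, a contradiction. So $D^{\kappa_0}=\N^A$, which proves the lemma if $s=1$.

Let $s>1$. We claim that each $L_t$ contains a leaf of some run with at least two leaves. Suppose that this fails for, say, $t=1$. Let $R^1$ and $R^2$ be the sets of roots obtained when $\Lambda$ is replaced by $\Lambda\cap L_1$ and by $\Lambda\cap(L_2\cup\dots\cup L_s)$. Then $R=R^1\cup R^2$. By minimality $\Omega$ is good in both restrictions, so $R$ is tame.

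Given a semilinear $\Phi\supseteq R$, choose invariants $I^1,I^2\subseteq\Phi$ for these restrictions, with $I^j$ inside the downward closure of $R^j$ taken within each cell. No inference with premises in $X\cup I^1\cup I^2$ and conclusion in $\Omega$ has one premise in $I^1$ and another in $I^2$. Indeed, raising its premises within their cells to members of $R^1$ and $R^2$ would give a run with at least two leaves, one of them in $L_1$. So $I^1\cup I^2$ is an $\Omega$-invariant, and $\Omega$ is good. This contradiction proves the claim.

By the claim, for each $t$ there is a step in which some premise other than the main one is the root of a run with a leaf in $L_t$. Take a cycle at $\kappa_0$ through these $s$ steps and execute it from a sufficiently large member of $R\cap\kappa_0$.
\end{proof}

\subsection{Reachable directions}

Let $\Gamma$ be the monoid of effects of cycles at $\kappa_0$, and let $F$ be the set of periods of $L_1,\dots,L_s$. Let $G\subseteq V$ be the group and $N\subseteq V$ the closed convex cone generated by $\Gamma\cup F$. Interiors are taken in $V$. A cycle at any cell has its effect in $G\cap N$, since it can be inserted any number of times into a cycle at $\kappa_0$.

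Fix $r_\kappa\in R\cap\kappa$ for each cell $\kappa$. The root of a run equals any of its leaves plus the effect of the path along the branch from that leaf. This has three consequences.
\begin{itemize}
\item Closing that path into a cycle by one of finitely many fixed paths, we get $R\subseteq B+N$ for a finite set $B$. By Lemma~\ref{l:large}, $N$ therefore contains a positive vector.
\item Paths with the same ends have effects congruent modulo $G$. Comparing an arbitrary run with one that has a leaf in every $L_t$, we get $R\cap\kappa\subseteq r_\kappa+G$. Every path from $\kappa$ to $\kappa'$ can be executed in $R$, so its effect lies in $r_{\kappa'}-r_\kappa+G$.
\item The group $G$ spans $V$, since otherwise $\Omega$ would be thin.
\end{itemize}

\begin{lemma}\label{l:ray}
Let $p\in G\cap\Int N$ be positive, and let $c\in r_\kappa+G$, possibly with negative coordinates. Then $c+np\in R$ for all large $n$.
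\end{lemma}

\begin{proof}
We may assume $\kappa=\kappa_0$, since a fixed path to $\kappa$ can be executed at the end. Choose a finite $\Gamma_0\subseteq\Gamma$ such that $\Gamma_0\cup F$ generates the group $G$ and a cone with $p$ in its interior. Then for some $j\ge1$,
\[
jp=v+g,\qquad v=v_1+\dots+v_s,
\]
where $v_t$ is an inner vector of $L_t$ and $g$ is a combination of all members of $\Gamma_0$ with positive integer coefficients. Let $\gamma$ be a cycle at $\kappa_0$ with effect $g$. Take a run as in Lemma~\ref{l:large} whose root $r$ enables $\gamma$.

It suffices to show, for every $c$, that $c+njp\in R$ for large $n$. After adding a multiple of $jp$ to $c$, we can write $c-r=v_1'+\dots+v_s'+g'$, where $v_t'$ is a sum of periods of $L_t$ and $g'\in\Gamma$. Add $v_t'+nv_t$ to the chosen leaf in $L_t$, for each $t$. For large $n$ the new leaves are in $\Lambda$. So by (M) we have $r'+nv\in R$, where $r'=r+\sum_tv_t'$.

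Now execute $\gamma$ $n$ times. This is possible, because after $i$ executions we are at $r'+(n-i)v+ijp\ge r$. We arrive at $r'+njp$. For large $n$ this enables a cycle with effect $g'$, which leads to $c+njp$.
\end{proof}

\subsection{Finitely many inequalities}

We next show that the nonnegative part of $N$ is described by finitely many rational inequalities. We need a many-sorted form of Kruskal's theorem, which we prove by the minimal bad sequence argument~\cite{NW}.

Consider finite trees with labels from a well-quasi-order (wqo). Each label has one of finitely many \emph{sorts}, and comparable labels have the same sort. The sort of a tree is that of its root. Put $\rho\sqsubseteq\rho'$ if the two trees have the same sort and $\rho'$ has a subtree $\rho''$, possibly $\rho'$ itself, such that the root label of $\rho$ is at most that of $\rho''$ and the immediate subtrees of $\rho$ can be mapped injectively to $\sqsubseteq$-larger immediate subtrees of $\rho''$. This relation is reflexive and transitive.

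\begin{lemma}\label{l:kruskal}
The relation $\sqsubseteq$ is a wqo.
\end{lemma}

\begin{proof}
We use induction on the number of sorts allowed at inner nodes. It suffices to consider trees of one sort $\kappa$. If $\kappa$ is not allowed at inner nodes, these trees are single leaves and we are done.

Otherwise suppose there is a bad sequence, and choose one, $\rho_0,\rho_1,\dots$, in which each tree is as small as possible given the previous ones. The set $\mathcal S$ of their proper subtrees of sort $\kappa$ is a wqo. Indeed, let $\sigma_0,\sigma_1,\dots$ be bad, with $\sigma_j$ a proper subtree of $\rho_{i_j}$. Dropping a prefix, we may assume that $i_0$ is the least $i_j$. Then $\rho_0,\dots,\rho_{i_0-1},\sigma_0,\sigma_1,\dots$ is bad, against minimality.

In the immediate subtrees of the $\rho_i$, replace each maximal subtree of sort $\kappa$ by a leaf labelled with that member of $\mathcal S$. The resulting trees have no inner nodes of sort $\kappa$, so they form a wqo by induction. Higman's lemma now gives $i<j$ with $\rho_i\sqsubseteq\rho_j$, a contradiction.
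\end{proof}

\begin{lemma}\label{l:cone}
There is a rational polyhedral cone $M$ with $N\subseteq M\subseteq V$ such that every nonnegative vector of $M$ belongs to $N$.
\end{lemma}

\begin{proof}
A \emph{marked inference} is an inference with conclusion in $\Omega$, with a nonempty set of distinguished premises from $\Omega$, its \emph{children}, and with all other premises in $X$. Its \emph{profile} is $(\kappa,\mu,u,a)$. Here $\kappa$ is the cell of the conclusion, $\mu\in\N^{\mathcal K}$ counts the children in each cell, $u$ is the sum of the children, and $a$ is the conclusion minus $u$. The set of profiles is tame by (T), with weights recording $\mu$ and $u$. Cover it by finitely many linear sets that it fills, on each of which $\kappa$ is constant and $\mu,u\ge0$. We call them \emph{pieces}. For a vector $f$ in the space of profiles, $\mu(f),u(f),a(f)$ denote its components.

A \emph{pump} is a member of $F$, or a vector $a(f)+y_1+\dots+y_j$, where $f$ is a period of a piece and $y_1,\dots,y_j\in R$ are distributed among the cells according to $\mu(f)$. Let $M$ be the convex cone generated by all pumps and all effects of cycles.

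\medskip\noindent\emph{Claim 1. For $g\in M$ and positive $p\in N$ there is $\sigma>0$ with $g+\sigma p\in N$.}

It suffices to treat a pump $g=a(f)+y_1+\dots+y_j$. Let $b$ be the base of the piece and $z$ the sum of its periods. Choose $\tau>0$ with $\tau p>u(f)$ on $A$. Since $G$ is a lattice spanning $V$, there are vectors $p_l\in G\cap\Int N$, $l\in\N$, at bounded distance from $l\tau p$. Take $l$ so large that $p_l>u(lf+z)$ on $A$.

For large $n$, some marked inference has profile $b+n(lf+z)$. Replace its children, within their cells, by $nl$ copies of $y_1,\dots,y_j$ and by copies of the $r_\kappa$. Then overwrite each carrier by $r_\kappa+np_l$, where $\kappa$ is its cell. For large $n$ all new children are in $R$ by Lemma~\ref{l:ray}, and (C) applies with $J=A$. The new conclusion is in the same cell as the old one, so it is in $R$. It equals
\[
n(lg+k'p_l)+O(n),
\]
where $k'\le k$ is the number of carriers and the constant in $O(n)$ does not depend on $l$. As $R\subseteq B+N$ and $p_l\in N$, the distance from $lg+kp_l$ to $N$ is bounded independently of $l$. Dividing by $l$ and passing to the limit gives $g+k\tau p\in N$. This proves Claim~1, and also $M\subseteq V$.

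\medskip\noindent\emph{Claim 2. Every nonnegative $g\in M$ is in $N$.}

Fix a positive $p\in N$, and let $\tau\ge0$ be least with $g+\tau p\in N$. If $\tau>0$, then $g+\tau p$ is positive. Claim~1 gives $\sigma>0$ with $g+\sigma(g+\tau p)\in N$. Then $g+\frac{\sigma}{1+\sigma}\tau p\in N$, against the choice of $\tau$.

\medskip\noindent\emph{Claim 3. The cone $M$ is generated by finitely many integer vectors.}

Label each inner node of a run with its profile and a piece containing it. Label each leaf with its configuration and a set $L_t$ containing it. One label is at most another if they name the same linear set and the second minus the first is a sum of its periods. This is a wqo by Dickson's lemma. With cells as sorts, Lemma~\ref{l:kruskal} gives a wqo $\sqsubseteq$ on runs.

We present a pump together with runs for its $y_i$. We present a step as a marked inference with one main child, together with \emph{side runs} for the other children. The \emph{size} of a presented pump or cycle is the largest number of nodes in one of these runs, or $0$ if there are none. We first show:
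\begin{itemize}
\item[$(*)$] If $\rho\sqsubseteq\rho'$, then the root of $\rho'$ minus the root of $\rho$ is a sum of pumps and effects of cycles, each of size less than the number of nodes of $\rho'$.
\end{itemize}
Let $\rho''$ be as in the definition of $\sqsubseteq$. The branch from the root of $\rho''$ to that of $\rho'$ is such a cycle. If $\rho$ and $\rho''$ are leaves, they differ by a sum of members of $F$. Otherwise their root profiles differ by a sum of periods $f$. The unmatched children of $\rho''$ are distributed among the cells according to the sum of the $\mu(f)$, so together with the vectors $a(f)$ they form pumps. The matched children are handled by induction. This proves $(*)$.

Put one presented step below another if their main children lie in the same cell, the label of the first is at most that of the second, and its side runs map injectively to $\sqsubseteq$-larger side runs of the second. By Higman's lemma this is a wqo. Choose finitely many \emph{basic} runs and \emph{basic} steps such that every run and every presented step is above a basic one. Let $M_0\subseteq M$ be the cone generated by $F$, the pumps made of basic runs, and the effects of simple cycles made of basic steps. It is finitely generated, and it contains the effect of every cycle of basic steps.

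We show by induction on $n$ that $M_0$ contains all pumps and all effects of cycles of size at most $n$. In a pump, replace each run by a basic run below it. By $(*)$, the original is the new pump plus pumps and cycles of smaller size. In a cycle, replace each step by a basic step below it, which has the same two cells. As in the proof of $(*)$, the original effect is the new effect, plus pumps of size at most $n$, plus pumps and cycles of smaller size. Hence $M=M_0$.

In particular $M$ is closed, so $N\subseteq M$.
\end{proof}

\subsection{The invariant}\label{s:end}

Let $J\subseteq A$. If some cycle at $\kappa_0$ has an effect that is negative on every coordinate of $J$, fix one and call it $\gamma_J$. For $J=\emptyset$ take the empty cycle. If there is none, the cone generated by $\Gamma$, projected to $\mathbb R^J$, misses the open negative orthant. By separation there is then a nonzero linear form $\ell_J$, supported on $J$ and with nonnegative real coefficients, that is nonnegative on $\Gamma$.

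Let $\mathcal L$ consist of these forms $\ell_J$ and of finitely many integer forms $\ell$, none identically zero on $V$, whose inequalities $\ell\ge0$ define $M$ in $V$. All members of $\mathcal L$ are nonnegative on $N$, and hence on effects of cycles. For $\ell\in\mathcal L$ and $c\in\kappa$ put
\[
h_\ell(c)=\ell(c)-\inf\{\ell(e):e\text{ is the effect of a path from }\kappa_0\text{ to }\kappa\}+n_0 .
\]
The infimum is finite, because a fixed path closes all these paths into cycles. As $R\subseteq B+N$, we can choose the integer $n_0$ so that all $h_\ell$ are nonnegative on $R$. No step decreases $h_\ell$.

Each set $\{c\in\Omega:h_\ell(c)<n\}$ is semilinear, initial and thin. For an integer form this is immediate. For $\ell_J$, the set is downward closed in each cell, and any coordinate with a positive coefficient is bounded on it.

Choose $K$ such that all the $\gamma_J$ are enabled at $(K,\dots,K)$. Let $E^\kappa\subseteq\N^A$ consist of the vectors $x+\bar e$, where $x\ge(K,\dots,K)$ and $e$ is the effect of a path from $\kappa_0$ to $\kappa$ enabled at $x$. This set is nonempty and upward closed. Define
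\[
W=\bigcup_{\kappa\in\mathcal K}\{c\in\kappa\cap(r_\kappa+G):\bar c\in E^\kappa\},\qquad
W_n=\{c\in W:h_\ell(c)\ge n\text{ for all }\ell\in\mathcal L\}.
\]
These sets are semilinear, and steps do not leave them.

\begin{lemma}\label{l:outside}
For every $n$, the set $\Omega\setminus W_n$ is good.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l:strips} to $D^\kappa=\N^A\setminus E^\kappa$. For a step $c\to_Rc'$ from $\kappa$ to $\kappa'$ and $e\in\N^J$, if $\bar c+e\in E^\kappa$ then $\bar c'+e\in E^{\kappa'}$. So each $D_J$ is initial. Starting from the empty set, add the sets $D_J$ by nonincreasing size of $J$. Next add the sets $\{h_\ell<n\}$ one by one. Finally add the rest of $\Omega\setminus W_n$, which lies outside the cosets $r_\kappa+G$ and so misses $R$. Each addition is thin, and Lemma~\ref{l:layer} applies.
\end{proof}

\begin{lemma}\label{l:inside}
Every linear set $L\subseteq W_0$ is disjoint from some $W_n$ or is filled by $R$.
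\end{lemma}

\begin{proof}
The periods of $L$ are nonnegative members of $G$, and every $\ell\in\mathcal L$ is nonnegative on them. If some $\ell$ vanishes on all of them, then $h_\ell$ is constant on $L$, and $L$ misses $W_n$ for large $n$.

Otherwise let $c\in L$ and let $w$ be an inner vector. Then $\ell(w)>0$ for all $\ell\in\mathcal L$, and in particular $w\in\Int M$. By the definition of $W$, we obtain $c$ by adding the effect of an enabled path to some $c_0\in\kappa_0\cap(r_{\kappa_0}+G)$ with all active coordinates at least $K$. This path is enabled at $c_0+nw$ too. So it suffices to show that $c_0+nw\in R$ for large $n$.

Let $J$ be the set of active coordinates on which $w$ is zero. A form $\ell_J$ would vanish on $w$, so $\gamma_J$ exists. Let $g$ be its effect. For a large integer $j$, the vector $p=jw-g$ is positive and lies in $G\cap\Int M$. All vectors of $V$ near $p$ are nonnegative members of $M$, so $p\in\Int N$ by Lemma~\ref{l:cone}.

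By Lemma~\ref{l:ray}, $c_0+iw+np\in R$ for $0\le i<j$ and all large $n$. From there we can execute $\gamma_J$ $n$ times, since after $l$ executions we are at $c_0+iw+(n-l)p+ljw\ge c_0$. We arrive at $c_0+(i+nj)w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:inv}]
We show that $\Omega$ is good, which contradicts the choice of the counterexample.

\emph{Tameness.} Let $\Phi$ be semilinear, and write $\Phi\cap W_0$ as a finite union of linear sets. By Lemma~\ref{l:inside} there is $n\ge0$ such that those filled by $R$ cover $\Phi\cap W_n$. The rest of $R\cap\Phi$ lies in $R\setminus W_n$, which is tame by Lemma~\ref{l:outside}. So $R$ is tame.

\emph{Integer forms.} Now (T$'$) shows that the effects of the steps between two given cells form a tame set. Cover each such set by finitely many linear sets that it fills. By Dickson's lemma we may assume that their bases are effects of steps, and we fix one such step for each base. Each period is a limit of scaled effects of steps that grow along a ray. Closing these steps into cycles by a fixed path shows that the period belongs to the closed cone generated by $\Gamma$. This closed cone is therefore generated by the periods and by the simple cycles made of the fixed steps, so it is rational polyhedral. Hence the forms $\ell_J$ can be chosen with integer coefficients. We make this choice. Lemmas~\ref{l:outside} and~\ref{l:inside} still hold, as they were proved for any choice.

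\emph{Invariants.} Let $\Phi\supseteq R$ be semilinear. The condition
\[
(c\in W\Rightarrow c'\in W)\ \wedge\ \bigwedge_{\ell\in\mathcal L}h_\ell(c)\le h_\ell(c')
\]
is now semilinear, and it holds whenever $c\to_Rc'$. By (T$'$) there is a semilinear $U$ with $R\subseteq U\subseteq\Phi\cap\Omega$ such that it holds whenever $c\to_Uc'$. Thus $\to_U$ leaves none of the sets $W_n$, and $U$ does not depend on $n$.

No linear subset of $W_0\setminus U$ is filled by $R$. By Lemma~\ref{l:inside}, $W_n\subseteq U$ for some $n$. By Lemma~\ref{l:outside} there is an $(\Omega\setminus W_n)$-invariant $I'\subseteq U$. Put $I=W_n\cup I'$, so that $R\subseteq I\subseteq U$. Let $c\in I$ and $c\to_Ic'$. If some premise is in $W_n$, take it as the main one to get $c'\in W_n$. Otherwise $c\in I'$ and $c\to_{I'}c'$, so $c'$ is in $W_n$ or in $I'$. Hence $I$ is an $\Omega$-invariant inside $\Phi$.
\end{proof}

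\subsection{Systems of bounded arity}

A \emph{rule} consists of states $q_1,\dots,q_m,q$ and a set $T\subseteq(\N^d)^{m+1}$. It yields the inferences
\[
(q_1,x_1)\dots(q_m,x_m)\vdash\Bigl(q,\ v+\sum_i(x_i-u_i)\Bigr),\qquad (u_1,\dots,u_m,v)\in T,\quad x_i\ge u_i .
\]
We call the rule tame or semilinear if $T$ is.

\begin{corollary}\label{c:rules}
Every finite set of tame rules yields a counter system. For a finite set of semilinear rules, it is decidable whether a given semilinear set contains a reachable configuration.
\end{corollary}

\begin{proof}
Condition (M) is clear, and (C) holds with all members of $P$ as carriers. Condition (T) follows from Lemma~\ref{l:tame}, applied for each rule to $T$ and $m$ copies of $Y$. For the second part of (T), let $\Phi$ describe the inferences whose weighted conclusion is outside the given superset, and intersect the resulting enlargements of $Y$.

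For semilinear rules, search in parallel for a derivation of a member of the given set, and for a semilinear inductive set disjoint from it. Both properties of the latter are Presburger sentences. By Theorem~\ref{t:inv} one of the searches succeeds.
\end{proof}

\section{\Ct{} on trees with additional binary relations}\label{s:logic}

We now prove Theorem~\ref{t:main}. Fix a normal form sentence $\varphi$ and an MSO side condition $\psi$. We first replace the uninterpreted binary relations by labels and matchings, and then check the matchings with a counter system.

\subsection{Labels and matchings}

Let $C=\sum_iC_i$. A $2$-type is \emph{quiet} if it does not entail $\lambda_i(x)\wedge\chi_i(x,y)$ for any $i$ such that $\bowtie_i$ is $\le$. A pair of distinct nodes with given $1$-types is \emph{forced} if there is no $2$-type $\beta$, agreeing with their $1$-types and position, such that both $\beta$ and $\beta^{-1}$ are quiet.

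Fix $2C^2+1$ colours. An \emph{extended type} consists of a $1$-type, a colour and a set of colours. For extended types, write $s\triangleright s'$ if the colour of $s'$ belongs to the set of $s$. A \emph{label} consists of an extended type $s$ and a list of at most $C$ \emph{requests} $(\beta,s')$, where $s\triangleright s'$ and $\beta$ is a $2$-type joining the $1$-types of $s$ and $s'$. A request is \emph{mutual} if also $s'\triangleright s$. We require of a label that:
\begin{itemize}\itemsep0pt
\item the colour of $s'$ in a mutual request differs from that in every other request on the list;
\item $\beta^{-1}$ is quiet in every request that is not mutual;
\item if the $1$-type of $s$ entails $\lambda_i$, then the number of requests with $\beta\models\chi_i$ is $\bowtie_iC_i$.
\end{itemize}

Consider a tree whose nodes carry labels, and write $s_v$ for the extended type of a node $v$. Let $\mathrm{req}(v,\theta,s')$ be the number of requests $(\beta,s')$ of $v$ in which $\beta$ has position $\theta$. Let $\mathrm{num}(v,\theta,s')$ be the number of nodes $w$ with $s_w=s'$ and $(v,w)$ in position $\theta$. The labelling is \emph{correct} if the following hold.
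\begin{enumerate}\itemsep0pt
\item[(a)] We have $\mathrm{req}(v,\theta,s')\le\mathrm{num}(v,\theta,s')$ for all $v,\theta,s'$.
\item[(b)] For every forced pair $(v,w)$, with position $\theta$, we have $s_v\triangleright s_w$ or $s_w\triangleright s_v$. Moreover, if $s_v\triangleright s_w$, then $\mathrm{req}(v,\theta,s_w)=\mathrm{num}(v,\theta,s_w)$.
\item[(c)] Let $s\triangleright s'\triangleright s$ and let $\beta$ entail $x\prec y$. There is a bijection from the nodes of extended type $s$ with request $(\beta,s')$ to the nodes of extended type $s'$ with request $(\beta^{-1},s)$, such that each matched pair is in the position given by $\beta$.
\end{enumerate}

\begin{lemma}\label{l:labels}
A tree with given $1$-types expands to a model of $\varphi$ if and only if it has a correct labelling with these $1$-types.
\end{lemma}

\begin{proof}
Take a model. For a node $v$, consider the conjuncts whose $\lambda_i$ holds at $v$. Let $O(v)$ consist of all witnesses for the $\le$-conjuncts among them, and of $C_i$ witnesses for each $\ge$-conjunct. Then $|O(v)|\le C$, and the type of $(v,w)$ is quiet whenever $w\notin O(v)$.

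Draw an edge from $u$ to $w\ne u$ if $v\in O(u)$ and $w\in O(v)$ for some $v$. Out-degrees are at most $C^2$, so every subgraph has a node with at most $2C^2$ neighbours, and our colours suffice for a proper colouring. Let $s_v$ consist of the $1$-type of $v$, its colour, and the set of colours of $O(v)$. The colouring ensures that
\begin{equation}\label{e:col}
\text{if }v\in O(u),\text{ then no member of }O(v)\setminus\{u\}\text{ has the colour of }u .
\end{equation}
For each $w\in O(v)$, give $v$ the request $(\beta,s_w)$, where $\beta$ is the type of $(v,w)$. By~\eqref{e:col}, this request is mutual exactly when $v\in O(w)$, and the requirements on labels follow. Condition (a) is clear. The pairs with $w\in O(v)$ and $v\in O(w)$ give the bijections in (c).

A forced pair has $w\in O(v)$ or $v\in O(w)$, which gives the first part of (b). If moreover $s_v\triangleright s_w$, then $w\in O(v)$ in either case, by~\eqref{e:col}. This applies to all nodes with the same extended type and position as $w$, which gives the second part.

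Conversely, take a correct labelling. Assign a \emph{target} node to each request. For mutual requests use the bijections from (c) and their inverses. For the other requests of a node choose distinct nodes of the requested extended types and positions, using (a). By the first requirement on labels, distinct requests of a node have distinct targets.

If a request $(\beta,s')$ of $v$ has target $w$, give $(v,w)$ the type $\beta$. This causes no conflict. Indeed, if $v$ is also a target of $w$, then the request is mutual, and the only request of $w$ with target $v$ is the matched one, $(\beta^{-1},s_v)$. By (b), every forced pair has received a type. Give each remaining pair a type that is quiet in both directions.

If $w$ is not a target of $v$, then the type of $(v,w)$ is quiet: it was either assigned in the last stage, or it is the inverse of a request that is not mutual. So for the $\le$-conjuncts only the targets of $v$ count. The third requirement on labels now shows that $\varphi$ holds.
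\end{proof}

\subsection{The counter system}

Call each instance of (c) a \emph{constraint}. It asks for a bijection from certain \emph{opening} nodes to certain \emph{closing} nodes, both recognised by their labels, in one of the five positions with $x\prec y$.

A child or next-sibling constraint says that each opening node has exactly one closing node in that position, and conversely. This is a first-order property of the labelled tree. So are (a) and (b), because $\mathrm{req}\le C$. Add to these properties $\psi$, and the necessary condition that the root closes no constraint and opens no far-sibling or free constraint. By the effective equivalence of MSO and automata on unranked trees~\cite{TATA}, their conjunction is recognised by an automaton with a finite set $Q$ of states, some of them final. We may assume that a state determines the label of its node. For each $q\in Q$, a regular language $H_q\subseteq Q^*$ gives the allowed sequences of states of the children.

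The remaining constraints are checked by counting \emph{tokens}. There is one coordinate for the closing tokens of each far-descendant constraint. There are two coordinates, for opening and closing tokens, for each free constraint. A configuration describes a node, and its vector counts the proper descendants that are not yet matched.

In a sequence $(q_1,x_1)\dots(q_m,x_m)$, place $i$ holds the \emph{deep} tokens counted by $x_i$. It also holds one \emph{top} token of each of the above kinds for which the label of $q_i$ is opening or closing, as appropriate. We let $(q_1,x_1)\dots(q_m,x_m)\vdash(q,x)$ if:
\begin{enumerate}\itemsep0pt
\item $q_1\dots q_m\in H_q$;
\item for each far-sibling constraint there is a bijection from the opening places to the closing places that sends each $i$ to some $j\ge i+2$;
\item $x$ counts the tokens left after deleting
\begin{itemize}\itemsep0pt
\item one deep closing token for each far-descendant constraint opened by the label of $q$, and
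\item for each free constraint, any number of disjoint pairs, each consisting of an opening token at a place $i$ and a closing token at a place $j>i$, not both top.
\end{itemize}
\end{enumerate}

\begin{lemma}\label{l:reach}
The sentence $\varphi\wedge\psi$ has a finite tree model if and only if $(q,0)$ is reachable for some final $q$.
\end{lemma}

\begin{proof}
Take a correctly labelled tree satisfying $\psi$, with its bijections and an accepting run of the automaton. Each node other than the root contributes its top tokens to the inference at its parent. For each matched far-descendant or free pair, perform the deletion at the lowest common ancestor of the pair. This gives a derivation of $(q,0)$.

Conversely, a derivation of $(q,0)$ is a labelled tree with an accepting run. Going upwards, identify each token with the node that contributed it. A deep token at place $i$ is then a proper descendant of the $i$th child, and a top token is that child itself. So every deletion matches two nodes in the required position. All tokens are eventually deleted, so these matchings are bijections. The far-sibling constraints hold by item~2. Now apply Lemma~\ref{l:labels}.
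\end{proof}

\begin{lemma}\label{l:axioms}
These inferences form a counter system. It is decidable whether a given semilinear set is inductive for it.
\end{lemma}

\begin{proof}
Additional tokens can be left undeleted, which gives (M).

For (C), the carriers are the first and the last place of $P$. Consider the deleted deep tokens that lie at places in $P$ and whose kinds are in $J$. After the replacement, take the opening ones from the first carrier and the closing ones from the last. The carriers hold enough tokens. Opening tokens only move left, closing tokens only move right, and deep tokens stay deep, so all deletions remain legal.

For (T), let $Y$ be a set of weighted configurations. We define a \emph{reader}: a system of rules with at most one premise that reads a sequence of members of $Y$ from left to right. Its state stores the last label read and the states of deterministic automata for all the $H_q$. Its counters are initially zero and store:
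\begin{itemize}\itemsep0pt
\item the total weight;
\item the numbers of \emph{kept} tokens of each kind, deep and top separately;
\item for each free constraint, the numbers of \emph{waiting} opening tokens, deep and top separately;
\item for each far-sibling constraint, the number of \emph{waiting} opening places.
\end{itemize}
On reading a place, the reader adds its weight and keeps its far-descendant tokens. For a free constraint, each closing token is either kept or deleted together with a waiting token, the two not both top. After that, each opening token is either kept or made waiting. For a far-sibling constraint, the counter is decremented if the current label is closing, and then incremented if the previous label is opening.

All decrements precede all increments. So for each pair of reader states these moves form a rule, whose set $T$ is the image of $Y$ under a semilinear relation independent of $Y$.

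A configuration of the reader has \emph{outputs} if nothing is waiting and the last label, if any, opens no far-sibling constraint. To produce an output, choose $q$ whose automaton accepts, delete one kept deep token for each far-descendant constraint opened by $q$, and return $q$, the numbers of remaining kept tokens, and the total weight. The output relation is semilinear and independent of $Y$. By construction, $\Post(Y)$ is the set of outputs of the reachable configurations of the reader.

Let $Y$ be tame. Then the reader has tame rules, so $\Post(Y)$ is tame by Corollary~\ref{c:rules} and Theorem~\ref{t:inv}. Let $\Psi\supseteq\Post(Y)$ be semilinear. By the same results, the reader has a semilinear inductive set $I$ all of whose outputs are in $\Psi$. Let $Y'$ consist of all weighted configurations whose reading never leads from $I$ to its complement. This set is Presburger definable and contains $Y$. The set $I$ is inductive for the reader of $Y'$, so $\Post(Y')\subseteq\Psi$. This proves (T).

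Finally, let $Y$ be a semilinear set of configurations, without weights. Its reader has semilinear rules, which we can compute. The set $Y$ is inductive exactly when no reachable configuration of the reader has an output outside $Y$. This is decidable by Corollary~\ref{c:rules}.
\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Bring the input into normal form and build the counter system above. Then run two searches in parallel.
\begin{enumerate}\itemsep0pt
\item Enumerate finite tree structures, and accept on finding a model of $\varphi\wedge\psi$.
\item Enumerate semilinear sets of configurations, and reject on finding an inductive one that contains no $(q,0)$ with $q$ final.
\end{enumerate}
The tests in the second search are effective by Lemma~\ref{l:axioms}, and rejection is correct by Lemma~\ref{l:reach}. If there is a model, the first search stops. If there is none, then by Lemma~\ref{l:reach} the complement of $\{(q,0):q\text{ final}\}$ is a semilinear superset of the reachable configurations. The second search then stops by Theorem~\ref{t:inv}.
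\end{proof}

\section{Data trees}

A \emph{data tree} is a finite ordered tree with unary predicates and an equivalence relation $\sim$ on its nodes. Jacquemard, Segoufin and Dimino~\cite{JSD} proved that satisfiability of $\FOt[{\downarrow},{\downarrow^+},{\rightarrow},{\rightarrow^+},{\sim}]$ over data trees and reachability in extended BVASS are effectively reducible to each other.

\begin{theorem}\label{t:data}
Reachability in extended BVASS is decidable. Hence so is satisfiability of $\FOt[{\downarrow},{\downarrow^+},{\rightarrow},{\rightarrow^+},{\sim}]$ over finite data trees.
\end{theorem}

\begin{proof}
An extended BVASS works bottom-up on binary trees. Like a BVASS, it changes its state and adds constants to its counters or subtracts them. In addition it has finitely many merging constraints. Each allows it, at a binary node, to subtract an arbitrary $n$ from a given counter of one child and from a given counter of the other, and to add $n$ to a given counter after the two vectors are summed. The vectors $u_1,u_2$ subtracted and the vector $v$ added in such a transition range over a computable semilinear set. So the transitions are semilinear rules, and Corollary~\ref{c:rules} applies.
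\end{proof}

Corollary~\ref{c:rules} also covers pushdown vector addition systems, first decided in~\cite{GKM}. Present such a system as a context-free grammar in Chomsky normal form with terminals in $\Z^d$. A configuration $(S,x,y)$ asserts that some word derived from $S$ leads from $x$ to $y$ within $\N^d$. A production $S\to a$ gives $(S,a^-,a^+)$, where $a^-$ and $a^+$ are the negative and positive parts of $a$. A binary production subtracts one and the same vector from the $y$ of its left premise and the $x$ of its right premise, and then adds the premises. These rules are semilinear and sound, and maximal subtraction yields the least pair $(x,y)$ for each word. So $(S,0,0)$ is reachable exactly when some word derived from $S$ leads from $0$ to $0$.

\end{document}
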